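\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\En}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\Hd}{\mathcal H^1}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\ins}{in}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{$\Gamma$-convergence of graph Ginzburg-Landau functionals\\ to the perimeter of the Brownian sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
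\footnotesize
{\bf Abstract.}
We find the continuum limit of the graph Ginzburg-Landau functional on the triangles of a uniformly random triangulation of the sphere of size $n$. For every fixed interface parameter $\e\ge0$ the functional, divided by $n^{1/4}$, $\Gamma$-converges in law to a deterministic surface tension times a perimeter on the Brownian sphere. Compactness holds, and an exact mass constraint may be imposed. The parameter $\e$, the symmetric double well and independent bounded noise in the weights affect only the surface tension. In particular the minimum bisection of a uniform cubic planar map has a scaling limit. The proof rests on two general results. The first reduces $\Gamma$-convergence on planar graphs of bounded degree to the convergence of a dual metric. The second shows that local metrics of finite range on a random triangulation are asymptotically proportional to the graph distance.

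\smallskip
{\bf AMS Subject Classifications:} 49J45, 35R02, 60D05, 05C80
\end{quote}

\section{Introduction}

\subsection{The graph Ginzburg-Landau functional}

On a graph with edge weights $\omega_e$ the Ginzburg-Landau functional is
\begin{equation}\label{eq:f}
f_\e(u):=\sum_{e}\omega_e\,(u_{e^+}-u_{e^-})^2+\frac1\e\sum_i W(u_i).
\end{equation}
Here $u$ is a real function on the nodes, $e^\pm$ are the nodes joined by $e$, and $W$ is a double well potential such as $s^2(s-1)^2$. Bertozzi and Flenner \cite{BF} used this discrete version of the Modica-Mortola energy \cite{Modica} to classify data. Van Gennip and Bertozzi \cite{vGB} showed that it $\Gamma$-converges to the graph cut as $\e\to0$, and they found its continuum limits on the square grid. They ended with questions about other graphs. They suggested triangulations as the next case, asked whether a continuum limit can exist for a graph that has no explicit spatial embedding, and asked whether minimizers are stable under noise in the weights.

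Much is now known about graphs placed in Euclidean space. Braides and Yip \cite{BY} treated the grid when the interface is as wide as the mesh. For random point clouds, Garc\'ia Trillos and Slep\v cev \cite{GTS} found the limit of the total variation, Thorpe and Theil \cite{TT} that of a Ginzburg-Landau functional, and M\"uller and Penrose \cite{MP} that of the minimum bisection. Cut energies on stationary random lattices and on planar Poisson-Delaunay triangulations were homogenized in \cite{ACR,BP}, and diffuse interfaces in stationary media in \cite{Morfe,Marziani}. In all of these works the ambient space supplies the notion of perimeter and the compactness theorem. Dense graphs need no ambient space, but their limit is a nonlocal functional \cite{BCD}.

\subsection{The limit on a random triangulation}

We consider a sparse graph which is defined by combinatorics alone. Choose a triangulation $T_n$ uniformly among all rooted triangulations of the sphere with $n+1$ vertices. The triangles are the nodes, as the squares of a grid are the pixels of an image, and nodes are joined across the edges of $T_n$. The resulting $3$-regular graph is a uniform cubic planar map. No positions or lengths are given.

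Le Gall \cite{LG13} proved that $T_n$, with distances divided by $n^{1/4}$, converges to the \emph{Brownian sphere} $X$; see also Miermont \cite{Miermont} for quadrangulations. This random space is homeomorphic to the $2$-sphere and has Hausdorff dimension four. Let $\Per$ be the relaxation of boundary length on $X$. Our main result, Theorem~\ref{thm:main}, is that
\begin{equation}\label{eq:main}
n^{-1/4}f_\e\ \overset{\Gamma}{\longrightarrow}\ \sigma(\e)\Per\qquad\text{in law, for every }\e\in[0,\infty),
\end{equation}
with a deterministic constant $\sigma(\e)\in(0,\infty)$. Sequences of bounded energy are compact, and the result persists under an exact mass constraint.

So a local continuum limit does exist without an embedding. On the square grid the anisotropy of the limit depends on the width of the interface \cite{vGB,BY}. In (\ref{eq:main}), by contrast, $\e$, $W$ and the law of the weights enter through one number, which gives a stability result for minimizers. The case $\e=0$ shows that the minimum bisection of a uniform cubic planar map, divided by $n^{1/4}$, converges in law to the least perimeter of a subset of $X$ of half the volume (Corollary~\ref{cor:min}). The closest earlier results are the isoperimetric bounds of Le Gall and Leh\'ericy \cite{LGL} for the infinite random quadrangulation and of Riera \cite{Riera} for the Brownian plane. These concern sets around a marked point and do not identify a variational limit.

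\subsection{Planar duality and local metrics}

The usual proofs of homogenization blow up to a half space and solve a cell problem there. Neither step is available on $X$. We replace them by two results of independent interest.

The first is deterministic. Cuts in a planar graph are cycles in its dual, and this is known to relate sharp interface problems to first-passage percolation \cite{BLPR,BP}. We show that the duality extends to diffuse interfaces. The functional $f_\e$ defines a metric $D_\e$ on the dual graph, and if this metric converges, then under mild conditions $f_\e$ $\Gamma$-converges to the perimeter of the limit metric (Theorem~\ref{thm:planar}). No doubling condition or Poincar\'e inequality is assumed.

The second identifies the limit of $D_\e$ on $T_n$. Curien and Le Gall \cite{CLG} proved that first-passage distances with independent weights, and two distances on the dual map, are asymptotically proportional to the graph distance; see \cite{Stufler} for simple triangulations. They expected the same for more general local modifications. Theorem~\ref{thm:local} proves this for local rules of finite range, and $D_\e$ can be approximated by such rules. The strategy of comparing thin layers with a half plane is theirs, and it relies on Krikun's skeleton decomposition \cite{Krikun}. We also use this decomposition to prove compactness and to handle the mass constraint.

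\subsection{Structure of the paper}

Section~\ref{sec:setup} fixes notation. Section~\ref{sec:planar} treats general planar graphs, and Section~\ref{sec:random} treats random triangulations. Section~\ref{sec:discussion} lists open questions. Three auxiliary lemmas are proved in Appendix~\ref{sec:deferred}.

\section{Setup}\label{sec:setup}

\subsection{Graph notation}

A planar map $T$ is a finite connected graph drawn in the sphere, up to deformation. Loops and multiple edges are allowed. We write $V$, $E$, $F$ for its vertices, edges and faces, and $d$ for the graph distance on $V$. The diameter of a set of edges or faces is that of its incident vertices. The functional (\ref{eq:f}) lives on the dual graph $G$. Its nodes are the faces of $T$, and $e^\pm$ are the faces on the two sides of $e\in E$. We assume that faces have at most $\Delta$ sides. Every connected planar graph $G$ of maximum degree at most $\Delta$ arises in this way.

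Sets of edges, and sets of faces, are added modulo $2$. For $A\subset F$ let $\partial A$ be the set of edges with exactly one side in $A$, so that $\partial(A+B)=\partial A+\partial B$. A vertex is \emph{odd} for $Z\subset E$ if it has odd degree in $Z$, and $Z$ is \emph{closed} if it has no odd vertex. A closed set is a union of edge-disjoint simple cycles. By planarity $Z$ is closed if and only if $Z=\partial A$ for some $A$. Its \emph{inside} $\ins Z$ is then whichever of $A$ and $F\setminus A$ has the smaller diameter, with $\ins\emptyset=\emptyset$. Ties are broken in any way which does not depend on the root of the map, if there is one.

\subsection{The functionals}

Throughout, the weights lie in a fixed interval $[\omega_-,\omega_+]\subset(0,\infty)$. The potential $W:\R\to[0,\infty)$ is continuous, vanishes exactly at $0$ and $1$, and satisfies:
\begin{enumerate}
\item[$(W_1)$] $W(1-s)=W(s)$ for all $s$;
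\item[$(W_2)$] $W$ is nondecreasing on $[0,s_0]$ for some $s_0\in(0,\frac12]$;
\item[$(W_3)$] $\liminf_{|s|\to\infty}W(s)/|s|>0$.
\end{enumerate}
We allow $\e=0$, with the convention $\infty\cdot0=0$. Thus $f_0(\one_A)=\sum_{e\in\partial A}\omega_e$, and $f_0=\infty$ on functions which are not binary.

For any $Z\subset E$, closed or not, and any $v:F\to[0,\frac12]$ put
\[
\En(Z,v):=\sum_{e\in Z}\omega_e(1-v_{e^+}-v_{e^-})^2+\sum_{e\notin Z}\omega_e(v_{e^+}-v_{e^-})^2+\frac1\e\sum_{i\in F}W(v_i).
\]
By $(W_1)$,
\begin{equation}\label{eq:fold}
f_\e(u)=\En(\partial A,v)\qquad\text{if $u=1-v$ on $A$ and $u=v$ on $F\setminus A$}.
\end{equation}
Define the cost of a set of edges and the \emph{interface metric} on $V$ by
\[
c_\e(Z):=\min_v\En(Z,v),\qquad D_\e(x,y):=\min\{c_\e(\gamma):\gamma\text{ is a path from $x$ to $y$ in }T\}.
\]

Let $(X,\rho)$ be a compact metric space with a Borel probability measure $\mu$ and one-dimensional Hausdorff measure $\Hd$. For a Borel set $\Omega\subset X$ let
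\[
\Per_\rho(\Omega):=\inf\Big\{\liminf_{k\to\infty}\Hd(\partial\Omega_k):\ \Omega_k\text{ Borel},\ \mu(\Omega_k\triangle\Omega)\to0\Big\},
\]
where $\partial$ is the topological boundary. For $u\in L^1(\mu)$ we set $\Per_\rho(u):=\Per_\rho(\Omega)$ if $u=\one_\Omega$ a.e., and $\Per_\rho(u):=\infty$ if $u$ is not binary.

\subsection{$\Gamma$-convergence}

Let $T_n$ be planar maps, let $\mu_n$ be the uniform probability measure on $F_n$, and let $\iota_n:V_n\to X$ be given. We extend $\iota_n$ by placing each edge and each face at the image of one of its vertices. Suppose that $(\iota_n)_*\mu_n\to\mu$ weakly. For $u_n:F_n\to\R$ and $u\in L^1(\mu)$ we write $u_n\to u$ if
\[
\int|u_n-\varphi\circ\iota_n|\,d\mu_n\to\int|u-\varphi|\,d\mu\qquad\text{for all }\varphi\in C(X).
\]
This is strong $L^1$ convergence with varying measures, in the spirit of \cite{GTS}. Since $C(X)$ is dense in $L^1(\mu)$, limits are unique and $\int u_n\,d\mu_n\to\int u\,d\mu$. We write $A_n\to\Omega$ for $\one_{A_n}\to\one_\Omega$. This is equivalent to the weak convergence $(\iota_n)_*(\one_{A_n}\mu_n)\to\one_\Omega\mu$, and so it is metrizable.

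\begin{definition}
Functionals $\mathcal F_n$ on $\R^{F_n}$ \emph{$\Gamma$-converge} to $\mathcal F$ if for every $u\in L^1(\mu)$:
\begin{enumerate}
\item[(LB)] $u_n\to u$ implies $\liminf\mathcal F_n(u_n)\ge\mathcal F(u)$;
\item[(UB)] some sequence $u_n\to u$ satisfies $\limsup\mathcal F_n(u_n)\le\mathcal F(u)$.
\end{enumerate}
\end{definition}

A fidelity term $\int|u-\varphi\circ\iota_n|\,d\mu_n$ with $\varphi\in C(X)$ converges along convergent sequences by definition. It can therefore be added in all the $\Gamma$-convergence results below.

\subsection{The Brownian sphere}\label{sec:brownian}

In this subsection and in Section~\ref{sec:random}, $T_n$ is uniform among the triangulations of the sphere with $n+1$ vertices and a distinguished oriented edge, the root edge. It has $2n-2$ faces. The weights are i.i.d.\ given $T_n$, and they may be constant. We put $N:=n^{1/4}$.

The space $(V_n,d/N)$ with its uniform probability measure converges in law, in the Gromov-Hausdorff-Prokhorov sense, to the Brownian sphere $(X,d_X,\mu)$; see \cite{LG13} and \cite[Theorem 6]{CLG}. We take this as the normalization of $d_X$ and write $\Per:=\Per_{d_X}$. Almost surely $X$ is homeomorphic to the $2$-sphere \cite{LGP}, $\mu$ has full support, and $\sup_x\mu(B(x,r))=O(r^3)$ as $r\to0$ \cite[Corollary 6.2]{LG10}. In particular $\mu$ vanishes on sets of finite $\Hd$ measure. The next lemma, proved in Appendix~\ref{sec:deferred}, allows us to count faces instead of vertices.

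\begin{lemma}\label{lem:euler}
Distribute the mass $\mu_n(i)$ of each face $i$ of $T_n$ among its vertices in any way. The Prokhorov distance in $(V_n,d/N)$ between the resulting measure and the uniform measure tends to zero, uniformly over all triangulations.
\end{lemma}

\section{$\Gamma$-convergence on planar graphs}\label{sec:planar}

\subsection{$\Gamma$-convergence and compactness}

In this section $T_n$ are deterministic weighted planar maps whose faces have at most $\Delta$ sides. Let $0\le\e_n\le\bar\e<\infty$, and let $D_n$ be the metric $D_{\e_n}$ on $V_n$. Let $N_n\to\infty$ with $N_n=o(|F_n|)$. Define
\[
\Phi_n(t):=\max\Big\{\mu_n\Big(\bigcup_j\ins\gamma_j\Big):\ \gamma_j\text{ simple cycles},\ |\gamma_j|\le tN_n,\ \sum_j|\gamma_j|\le N_n\Big\}.
\]
We make three assumptions.
\begin{enumerate}
\item[$(H_1)$] $\iota_n(V_n)\to X$ in the Hausdorff distance, $(\iota_n)_*\mu_n\to\mu$, and
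\[
\max_{x,y\in V_n}\big|N_n^{-1}D_n(x,y)-\rho(\iota_nx,\iota_ny)\big|\to0.
\]
\item[$(H_2)$] $X\setminus\{x\}$ is connected for every $x$, and $\mu$ vanishes on compact sets of finite $\Hd$ measure.
\item[$(H_3)$] $\lim_{t\to0}\limsup_n\Phi_n(t)=0$.
\end{enumerate}
The last one prevents a phase from being made up of many small regions with narrow necks.

\begin{theorem}[$\Gamma$-convergence]\label{thm:planar}
Under $(H_1)$--$(H_3)$, $N_n^{-1}f_{\e_n}\overset{\Gamma}{\to}\Per_\rho$.
\end{theorem}

\begin{theorem}[Compactness]\label{thm:compact}
Under $(H_1)$--$(H_3)$, every sequence with $f_{\e_n}(u_n)=O(N_n)$ has a subsequence which converges to some $\one_\Omega$ with $\Per_\rho(\Omega)<\infty$.
\end{theorem}

We begin with two lemmas about a single map and $\e\in[0,\bar\e]$. Their constants depend only on $\Delta$, $\omega_\pm$, $W$ and $\bar\e$.

\begin{lemma}\label{lem:cost}
The set function $c_\e$ is increasing and subadditive, and $\kappa|Z|\le c_\e(Z)\le\omega_+|Z|$ for a constant $\kappa>0$. Hence $D_\e$ is a metric with $\kappa d\le D_\e\le\omega_+d$. As $\e'\to\e$, the ratio $c_{\e'}(Z)/c_\e(Z)$ tends to $1$, uniformly in the map and in $Z\ne\emptyset$.
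\end{lemma}

\begin{proof}
Since $v\le\frac12$ we have $|v_{e^+}-v_{e^-}|\le1-v_{e^+}-v_{e^-}$. So $\En(Z,v)$ increases with $Z$. Comparing term by term gives
\[
\En\big(Z\cup Z',\max(v,v')\big)\le\En(Z,v)+\En(Z',v'),
\]
which is subadditivity. The choice $v=0$ gives $c_\e\le c_0\le\omega_+|Z|$.

Fix $s\in(0,\frac12)$. An edge $e\in Z$ either contributes at least $\omega_e(1-2s)^2$, or borders a face with $v_i>s$. A face borders at most $\Delta$ edges, so
\[
c_\e(Z)\ge\sum_{e\in Z}\min\Big\{\omega_e(1-2s)^2,\ (\Delta\e)^{-1}\min_{[s,1/2]}W\Big\}.
\]
This gives $\kappa$, and also the last claim for $\e=0$. For $\e>0$ that claim follows from the inequalities $(\e_1/\e_2)c_{\e_1}\le c_{\e_2}\le c_{\e_1}$, valid for $0<\e_1\le\e_2$.
\end{proof}

Let $U_R(Z)$ be the set of faces within distance $R$ in $G$ of a face bordering $Z$. For $U\subset F$ let $\En(Z,v;U)$ be the part of $\En(Z,v)$ which comes from faces in $U$ and from edges with both sides in $U$.

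\begin{lemma}[Localization]\label{lem:localize}
For every $\delta>0$ there is an integer $R$ with the following property. Given $Z'\subset Z$ and $v$, there is a $v'$ which vanishes outside $U_{R-1}(Z')$ and satisfies
\[
\En(Z',v')\le(1+\delta)\,\En\big(Z,v;U_R(Z')\big).
\]
\end{lemma}

\begin{proof}
Call the energy on the right $\En_0$. For $\eta\in(0,s_0)$ let $\tau$ be the continuous function which is zero on $[0,\eta]$, affine on $[\eta,s_0]$ and the identity on $[s_0,\frac12]$. It has Lipschitz constant $L=s_0/(s_0-\eta)$, it fixes $\frac12$, and $W\circ\tau\le W$ by $(W_2)$. So replacing $(Z,v)$ by $(Z',\tau\circ v)$ multiplies each term of the energy by at most $L^2$.

At most $C_\eta\En_0$ faces of $U_R(Z')$ have $v_i>\eta$. Hence for some $k\in\{0,\dots,R-1\}$ at most $C_\eta\En_0/R$ of them lie in $U_k(Z')\setminus U_{k-1}(Z')$, where $U_{-1}:=\emptyset$. Let $v':=\tau\circ v$ on $U_k(Z')$ and $v':=0$ elsewhere. Then
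\[
\En(Z',v')\le\big(L^2+\Delta\omega_+C_\eta/R\big)\En_0 .
\]
Choose first $\eta$ and then $R$.
\end{proof}

The next lemma contains the topology that we need. It does not use $(H_3)$.

\begin{lemma}\label{lem:top}
Assume $(H_1)$ and $(H_2)$.
\begin{enumerate}
\item[(1)] Any $x,y\in X$ are joined by a curve of length at most $(\omega_+/\kappa)\rho(x,y)$.
\item[(2)] Let $U\subset X$ be open and connected, and suppose that $\iota_n(\partial A_n)$ eventually avoids each compact subset of $U$. Let $K\subset U$ be compact. Then for large $n$ either all or none of the faces placed in $K$ belong to $A_n$.
\item[(3)] For each $s>0$ there is a $t>0$ such that, for large $n$, every closed $Z\subset E_n$ with $\diam Z\le tN_n$ satisfies $\diam\ins Z\le sN_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply the Arzel\`a-Ascoli argument to geodesics of $T_n$, using $\kappa d\le D_n\le\omega_+d$.

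(2) By (1), $X$ is locally path connected, so $K$ lies in a compact connected $K'\subset U$. Join two faces placed in $K$ by a chain of points of $K'$ with steps smaller than $s$. Approximate these points by vertices, and join consecutive ones by geodesics. The image of the resulting path stays within $Cs$ of $K'$. For small $s$ and large $n$, independent of the two faces, the path therefore avoids the vertices of $\partial A_n$. So all faces incident to it lie on the same side of $\partial A_n$.

(3) Otherwise there are, along a subsequence, closed sets $Z_n$ whose images shrink to a point $x$ and whose two sides both have diameter greater than $sN_n$. Apply (2) with $U=X\setminus\{x\}$ and with $K$ the complement of a small open ball around $x$. One side of $Z_n$ is then placed entirely in this ball, which is a contradiction.
\end{proof}

\begin{lemma}[Lower bound]\label{lem:lower}
Suppose that $N_n^{-1}f_{\e_n}(u_n)\to L<\infty$. Then a subsequence of $u_n$ converges to some $\one_\Omega$ with $\Per_\rho(\Omega)\le L$.
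\end{lemma}

\begin{proof}
We pass to subsequences without relabeling. Let $A_n:=\{u_n>\frac12\}$. By $(W_3)$, for each $t>0$ we have $\operatorname{dist}(s,\{0,1\})\le t+C_tW(s)$ on $\R$. As $N_n=o(|F_n|)$, it follows that $\int|u_n-\one_{A_n}|\,d\mu_n\to0$. Truncation lowers the energy, so we may assume $0\le u_n\le1$. Then $f_{\e_n}(u_n)=\En(\partial A_n,v_n)$ with $v_n:=\min(u_n,1-u_n)$, and $|\partial A_n|\le CN_n$ by Lemma~\ref{lem:cost}.

\smallskip
{\bf Step 1: the limit set.} Split $\partial A_n$ into simple cycles $\gamma_{n,1},\gamma_{n,2},\dots$ in order of decreasing length, so that $|\gamma_{n,j}|\le CN_n/j$. Put
\[
A_n^k:=A_n+\sum_{j>k}\ins\gamma_{n,j},\qquad\text{so that}\qquad\partial A_n^k=\gamma_{n,1}\cup\dots\cup\gamma_{n,k}.
\]
For $k\ge2C$ the cycles with $j>k$ can be arranged in at most $2C+1$ groups, each of total length at most $N_n$. Hence $(H_3)$ gives
\[
e_k:=\limsup_n\mu_n(A_n+A_n^k)\to0\qquad\text{as }k\to\infty.
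\]
We may assume that for each $j$ the cycle $\gamma_{n,j}$ is either eventually absent, or its image converges uniformly to a Lipschitz curve $\gamma_j$. The union $K_k$ of these curves over $j\le k$ has finite length, so $\mu(K_k)=0$.

The set $X\setminus K_k$ has countably many components, all open. By Lemma~\ref{lem:top}(2) and a diagonal argument there is, for every $k$, a union $\Omega_k$ of components such that $A_n^k$ and $\iota_n^{-1}(\Omega_k)$ eventually agree over each compact subset of $X\setminus K_k$. Since $\partial\Omega_k\subset K_k$ and $\mu(K_k)=0$, we get $A_n^k\to\Omega_k$ and $\mu(\Omega_k\triangle\Omega_l)\le e_k+e_l$. Thus $\Omega_k$ converges in measure to a set $\Omega$, and $u_n\to\one_\Omega$.

\smallskip
{\bf Step 2: its perimeter.} Let $\nu_n$ be the measure on $X$ which places each term of $N_n^{-1}\En(\partial A_n,v_n)$ at the image of its edge or face. We may assume that $\nu_n\to\nu$ weakly, and then $\nu(X)=L$.

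Let $\alpha$ be a subcurve of some $\gamma_j$, with endpoints $x$ and $y$. It is the limit of subpaths $\alpha_n$ of $\gamma_{n,j}$. By Lemma~\ref{lem:localize},
\[
c_{\e_n}(\alpha_n)\le(1+\delta)\,\En\big(\partial A_n,v_n;U_R(\alpha_n)\big).
\]
The image of $U_R(\alpha_n)$ eventually lies in any neighborhood of $\alpha$. Using $(H_1)$ and letting $\delta\to0$, we obtain
\begin{equation}\label{eq:arc}
\rho(x,y)\le\nu(\alpha).
\end{equation}

We conclude as in the proof of Go\l\c ab's theorem in \cite{AT}. Parametrize $\gamma_j$ by arc length. By metric differentiability \cite{Kirchheim}, $\rho(\gamma_j(t-r),\gamma_j(t+r))/(2r)\to1$ as $r\to0$ for almost every $t$. Hence (\ref{eq:arc}) gives
\[
\liminf_{r\to0}\frac{\nu(\overline B(x,r))}{2r}\ge1\qquad\text{for $\Hd$-a.e. }x\in K_k.
\]
The density theorem for Hausdorff measures in metric spaces \cite[2.10.19(3)]{Federer} now gives $\Hd(K_k)\le\nu(X)$. So $\Hd(\partial\Omega_k)\le L$ for every $k$, and $\Per_\rho(\Omega)\le L$.
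\end{proof}

\begin{lemma}[Upper bound]\label{lem:upper}
For every Borel set $\Omega$ there are sets $A_n\to\Omega$ with $\limsup N_n^{-1}c_{\e_n}(\partial A_n)\le\Per_\rho(\Omega)$.
\end{lemma}

\begin{proof}
By a diagonal argument it suffices to assume that $K:=\partial\Omega$ has finite length, and to obtain the bound $\Hd(K)$. Let $B_n$ be the set of faces placed in $\Omega$. Then $B_n\to\Omega$ because $\mu(K)=0$. By Lemma~\ref{lem:top}(1) the image of $\partial B_n$ lies within $o(1)$ of $K$. We will straighten $\partial B_n$. Fix $s>0$ and a much smaller $t>0$.

\smallskip
{\bf Step 1: cutting $K$.} There are a finite set $J\subset K$ and compact sets $K_1,\dots,K_m$ of diameter at most $t$ with union $K$, such that $K_i\cap K_j\subset J$ for $i\ne j$, and such that $J\cap K_i$ lies in a single component of $K_i$.

Indeed, by Eilenberg's inequality almost every sphere around a given point meets $K$ in a finite set. Cover $K$ by finitely many open balls of radius less than $t/2$ whose spheres have this property, and let $J$ consist of the points of $K$ on these spheres. Intersect $K$ with each closed ball in turn and remove the preceding open balls. Finally split each resulting set into finitely many disjoint compact sets, so as to separate the points of $J$ which lie in different components. This is possible because components and quasi-components of a compact metric space coincide. Note that $\sum_i\Hd(K_i)=\Hd(K)$.

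Any subset of $J\cap K_i$ of even size can be split into pairs $\{z,z'\}$ with
\begin{equation}\label{eq:pair}
\sum\rho(z,z')\le\Hd(K_i).
\end{equation}
To see this, recall that a continuum of finite length is arcwise connected \cite[Section 4.4]{AT}. So $K_i$ contains a finite tree through the given points. In a tree, a pairing of least total length uses arcs which overlap in at most finitely many points.

\smallskip
{\bf Step 2: the new boundary.} Split $\partial B_n$ into sets $Z_{n,i}$ by assigning each edge to a nearest $K_i$. Each vertex is odd for an even number of these sets. If $x$ is odd for $Z_{n,i}$, then $\iota_n(x)$ is therefore within $o(1)$ of $K_i$ and of another $K_j$. By compactness it is within $o(1)$ of a point $z(x)\in J\cap K_i$. For large $n$ this point does not depend on $i$.

Let $J_{n,i}$ be the set of $z\in J$ which equal $z(x)$ for an odd number of odd vertices $x$ of $Z_{n,i}$. It has even size. For $z\in J$ choose vertices $x_n(z)$ whose images tend to $z$. Pair the points of $J_{n,i}$ as in (\ref{eq:pair}). Let $Y_{n,i}$ be the sum, over the pairs, of paths which realize $D_n(x_n(z),x_n(z'))$. By Lemma~\ref{lem:cost} and $(H_1)$, the set $Y_n:=\sum_iY_{n,i}$ satisfies
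\[
c_{\e_n}(Y_n)\le\big(\Hd(K)+o(1)\big)N_n .
\]

{\bf Step 3: the new set.} Let $p(x)$ be a geodesic from $x$ to $x_n(z(x))$, and put
\[
Z'_{n,i}:=Z_{n,i}+Y_{n,i}+\sum_{x\text{ odd for }Z_{n,i}}p(x).
\]
This set is closed, and its diameter is at most $CtN_n$ for large $n$. Each $p(x)$ occurs for an even number of indices $i$, so $\sum_iZ'_{n,i}=\partial B_n+Y_n$. Hence
\[
A_n:=B_n+\sum_i\ins Z'_{n,i}
\]
has boundary $Y_n$. If $t$ is small enough, Lemma~\ref{lem:top}(3) shows that $A_n$ and $B_n$ differ only at faces placed within $s$ of $K$. Thus $\limsup_n\mu_n(A_n+B_n)\le\mu\{\rho(\cdot,K)\le s\}$, which tends to zero with $s$. Another diagonal argument ends the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:planar} and \ref{thm:compact}]
Lemma~\ref{lem:lower}, which applies to every subsequence, gives compactness and (LB). For (UB) take the sets $A_n$ of Lemma~\ref{lem:upper}, choose $v_n$ attaining $c_{\e_n}(\partial A_n)$, and define $u_n$ by (\ref{eq:fold}). If $\Per_\rho(\Omega)<\infty$, then $\int v_n\,d\mu_n\to0$ as in Lemma~\ref{lem:lower}, so $u_n\to\one_\Omega$. If the limit energy is infinite, any convergent sequence will do, and one is obtained by approximating with continuous functions.
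\end{proof}

\subsection{Constraints}

In Euclidean space a small error in mass is repaired by adding a small ball. On a general graph we need a substitute.
\begin{enumerate}
\item[$(H_4)$] For each $s>0$ there are $t>0$ and, for large $n$, sets $Q_n\subset F_n$ with $t\le\mu_n(Q_n)\le s$ and the following property. For every integer $k\in[0,|Q_n|]$ some $Q\subset Q_n$ has $|Q|=k$ and $|\partial Q|\le sN_n$.
\end{enumerate}

\begin{theorem}[Constraints]\label{thm:mass}
Assume $(H_1)$--$(H_4)$. Let $k_n$ be integers with $k_n/|F_n|\to M\in(0,1)$. Theorems~\ref{thm:planar} and \ref{thm:compact} remain true when $f_{\e_n}$ is restricted to $\sum_iu_i=k_n$ and $\Per_\rho$ is restricted to $\mu(\Omega)=M$. Moreover
\[
N_n^{-1}\min\Big\{f_{\e_n}(u):\sum_iu_i=k_n\Big\}\to\min\{\Per_\rho(\Omega):\mu(\Omega)=M\}\in(0,\infty).
\]
\end{theorem}

We use a variant of the fundamental cycle argument of Lipton and Tarjan \cite{LT}, proved in Appendix~\ref{sec:deferred}.

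\begin{lemma}\label{lem:piece}
Suppose that $V$ is covered by $m$ balls of radius $R$ for $d$. Let $k\ge1$ be an integer and let $B\subset F$ satisfy $|B|\ge(m+1)\Delta k$. Then some $B'\subset F$ has $k\le|B\cap B'|\le\Delta k$ and $|\partial B'|\le3(2R+1)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
The constraint passes to limits, so only (UB) needs attention. Let $\mu(\Omega)=M$ and $\Per_\rho(\Omega)<\infty$, and let $u=u_n$ be the recovery sequence constructed above. When $\e_n\le N_n^{-1/2}$ we use $u=\one_{A_n}$ instead, as the last claim of Lemma~\ref{lem:cost} allows. Fix $s<\frac12\min(M,1-M)$, take $t$ and $Q_n$ from $(H_4)$, and put
\[
b(u):=k_n-\sum_{i\notin Q_n}u_i .
\]

Suppose first that $b(u)\in[0,|Q_n|]$. Replace $u$ on $Q_n$ by the indicator of the subset of size $\lfloor b(u)\rfloor$ given by $(H_4)$, and put the fractional part of $b(u)$ on one further face of $Q_n$. The constraint now holds. There is no fractional part when $\e_n\le N_n^{-1/2}$, so the energy grows by at most $2\omega_+sN_n+O(N_n^{1/2})$.

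Otherwise $b(u)$ misses this interval by $o(|F_n|)$. By symmetry assume $b(u)>|Q_n|$. The set $B:=\{i\notin Q_n:u_i\le\frac12\}$ has at least $(1-M)|F_n|/3$ faces, and $V_n$ is covered by a bounded number of balls of radius $sN_n$. Apply Lemma~\ref{lem:piece} with $k=\lceil t'|F_n|\rceil$, for a small constant $t'<t/(2\Delta)$, and set $u=1$ on $B'$. This costs at most $CsN_n$. It lowers $b(u)$ by an amount between $k/2$ and $\Delta k+o(|F_n|)$, so we are back in the first case.

In total $u$ has changed by at most $2s+o(1)$ in $L^1(\mu_n)$. Letting $s\to0$ slowly proves (UB).

Starting from $u=0$, a bounded number of the same steps gives admissible functions of energy $O(N_n)$. So the minima converge to a finite minimum, by $\Gamma$-convergence and compactness. If it were zero, Lemma~\ref{lem:upper} would give sets with $|\partial A_n|=o(N_n)$ and $\mu_n(A_n)\to M$. This contradicts $(H_3)$, because $A_n$ or its complement is the sum of the insides of the cycles forming $\partial A_n$.
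\end{proof}

\section{The $\Gamma$-limit on random triangulations}\label{sec:random}

\subsection{$\Gamma$-convergence, compactness and minimizers}

We return to the setting of Section~\ref{sec:brownian}. As the limit space is random, we express convergence in law through couplings.

\begin{theorem}[$\Gamma$-convergence and compactness]\label{thm:main}
There is a continuous nonincreasing function $\sigma:[0,\infty)\to(0,\infty)$, depending only on $W$ and on the law of the weights, with the following property. Every subsequence has a further subsequence along which the weighted triangulations $T_n$ can be coupled with $X$ so that, almost surely, there are maps $\iota_n$ satisfying:
\begin{enumerate}
\item[(1)] $(H_1)$ holds with $N_n=n^{1/4}$, with the graph distance in place of $D_n$, and with $\rho=d_X$.
\item[(2)] Whenever $\e_n\to\e\in[0,\infty)$, we have $n^{-1/4}f_{\e_n}\overset{\Gamma}{\to}\sigma(\e)\Per$. Every sequence with $f_{\e_n}(u_n)=O(n^{1/4})$ has a convergent subsequence.
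\item[(3)] Statement (2) remains true under the constraints $\sum_iu_i=k_n$ and $\mu(\Omega)=M$, for any integers $k_n$ with $k_n/|F_n|\to M\in(0,1)$.
\end{enumerate}
For unit weights $\sigma(0)=1$.
\end{theorem}

Let $I(M):=\min\{\Per(\Omega):\mu(\Omega)=M\}$ be the isoperimetric profile of the Brownian sphere. Let $I_n(k):=\min\{|\partial A|:A\subset F_n,\ |A|=k\}$, so that $I_n(n-1)$ is the minimum bisection.

\begin{corollary}[Minimizers]\label{cor:min}
Let $\e_n$ and $k_n$ be as in Theorem~\ref{thm:main}. Almost surely the minimum $I(M)$ is attained, positive and finite. Along the full sequence:
\begin{enumerate}
\item[(1)] $n^{-1/4}\min\{f_{\e_n}(u):\sum_iu_i=k_n\}\to\sigma(\e)I(M)$ in law. In particular $n^{-1/4}I_n(n-1)\to I(\frac12)$ in law.
\item[(2)] If $u_n$ attains the minimum in (1), there are sets $A_n$ with $|A_n|=k_n$ such that, in probability,
\[
\int|u_n-\one_{A_n}|\,d\mu_n\to0\qquad\text{and}\qquad|\partial A_n|/I_n(k_n)\to1 .
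\]
\end{enumerate}
\end{corollary}

Thus a minimizer for noisy weights is close to an asymptotically optimal cut of the unweighted graph, even when the noise is not small. To prove these results we verify $(H_1)$, $(H_3)$ and $(H_4)$ in Sections~\ref{sec:metrics}--\ref{sec:reservoir}.

\subsection{Layers}\label{sec:layers}

We recall the facts that we use from \cite[Section 2]{CLG}. The number $t_{m,p}$ of rooted triangulations of a $p$-gon with $m\ge1$ inner vertices satisfies
\begin{equation}\label{eq:count}
t_{m,p}\le C\sqrt p\;12^p\,m^{-5/2}(12\sqrt3)^m ,
\end{equation}
and the reverse inequality holds, with another constant, when $p\le\sqrt m$. The Boltzmann law gives such a triangulation the probability $(12\sqrt3)^{-m}/\mathcal Z(p)$, where $\mathcal Z(p)\asymp12^pp^{-5/2}$. Here $m=0$ is allowed, and a single edge counts as a triangulation of the $2$-gon. The numbers
\[
\theta(k):=12^{1-k}\mathcal Z(k+2)/(12\sqrt3)\asymp(1+k)^{-5/2},\qquad k\ge0,
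\]
form a probability distribution of mean one. The $h$-th iterate of its generating function $g$ is
\begin{equation}\label{eq:g}
g_h(z)=1-\big(h+(1-z)^{-1/2}\big)^{-2}.
\end{equation}

A \emph{block} is obtained by sampling $k$ from $\theta$, filling a $(k+2)$-gon with a Boltzmann triangulation, and attaching one more triangle along a side. It has one top edge, which belongs to the extra triangle, two lateral edges and $k$ bottom edges. If the filling has $m$ inner vertices, the block has $\xi=1+k+2m$ triangles. So (\ref{eq:count}) and its reverse give
\begin{equation}\label{eq:xi}
\EE[\xi\mid k]\le C(1+k)^2,\qquad\PP(\xi\ge k^2\mid k)\ge1/C .
\end{equation}
Attaching independent blocks to the bottom edges, recursively, gives a Galton-Watson tree of blocks. Let $\PP_q$ be the law of $q$ independent trees, and let $Y_h$ be the size of generation $h$. By (\ref{eq:g}), $\PP_1(Y_h>0)=(h+1)^{-2}$ and
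\begin{equation}\label{eq:pi}
\pi_h(p):=\PP_p(Y_h=1)=p\,(h+1)^{-3}\big(1-(h+1)^{-2}\big)^{p-1}\le(h+1)^{-1}.
\end{equation}

Keep the blocks of generations $0,\dots,h-1$, and glue consecutive blocks of each generation along their lateral edges. This is the \emph{strip} of width $q$ and depth $h$. If $Y_h>0$, gluing its two lateral sides gives a \emph{cylinder}. Edges always carry i.i.d.\ weights. From each top vertex the lateral edges form a \emph{downward path}. Two downward paths merge within $j$ steps if no tree between them has $Y_j>0$.

Let $x_0$ be the origin of the root edge of $T_n$, and call $d(x_0,x)$ the height of $x$. Let $o$ be uniform among the other $n$ vertices, and let $H$ be its height. Doubling the root edge and inserting a loop identifies $T_n$ with a uniform triangulation of the $1$-gon with $n$ inner vertices. This changes no distance, and it affects only the edges at $x_0$.

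For $1\le r<H$ take the faces which have a vertex of height less than $r$, and fill in all complementary components except the one containing $o$. The result is the \emph{hull} of radius $r$. It is separated from the remaining \emph{outer part} by a simple cycle $\partial_r$ of vertices of height $r$. Let $\partial_0$ be the loop at the root. The skeleton decomposition is a bijection between hulls with a marked vertex on $\partial_r$ and strips of depth $r$ with $Y_r=1$. The hull is the corresponding cylinder, and $\partial_{r-j}$ consists of the top edges of generation $j$. We mark a uniform vertex of $\partial_r$, and write $S_{r,h}$ for the strip formed by the first $h$ generations. Its cylinder is the \emph{layer} between $\partial_r$ and $\partial_{r-h}$.

For $0<t<\delta<1$ let $\G$ be the event that:
\begin{enumerate}
\item[(a)] $4\delta N\le H\le N/\delta$;
\item[(b)] every ball of radius $\delta N/2$ contains at least $tn$ vertices;
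\item[(c)] every closed set of diameter at most $tN$ has an inside of diameter at most $\delta N/2$.
\end{enumerate}
We can choose $t=t(\delta)$ so that
\begin{equation}\label{eq:good}
\lim_{\delta\to0}\liminf_n\PP(\G)=1.
\end{equation}
This follows from Section~\ref{sec:brownian} and Skorokhod's representation theorem. For (c) one applies Lemma~\ref{lem:top}(3) with $\e_n=0$ and unit weights, so that $D_n=d$.

Put $\G_r:=\G\cap\{r\le H-\delta N\}$. On $\G_r$ the outer part has at least $tn$ inner vertices, by (b). Since $\partial_r$ separates $x_0$ from $o$, condition (c) gives
\begin{equation}\label{eq:wide}
\diam\partial_r>tN\qquad\text{on }\G_r,\text{ if }r\ge\delta N .
\end{equation}
Unless we say otherwise, constants in the rest of this section may depend on $\delta$.

\begin{lemma}\label{lem:dom}
For $1\le h\le r$ and every measurable $\Psi\ge0$ on strips of depth $h$,
\[
\EE[\Psi(S_{r,h});\G_r]\le C\sum_{q\ge1}q^{-1/2}\,\EE_q\big[\Psi\,\pi_{r-h}(Y_h)\big].
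\]
\end{lemma}

\begin{proof}
This is the absolute continuity argument of \cite{CLG}. Fix a strip of width $q$ and depth $r$ with $Y_r=1$, and suppose that its cylinder has $l$ vertices besides the bottom one. A block with $k$ bottom edges and $m$ inner vertices has probability $12^{1-k}(12\sqrt3)^{-1-m}$. Over all blocks, the numbers $1-k$ sum to $q-1$ and the numbers $1+m$ sum to $l$. So the strip has $\PP_q$-probability $12^{q-1}(12\sqrt3)^{-l}$.

If $n-l\ge tn$, then by (\ref{eq:count}) the probability that $S_{r,r}$ equals this strip is at most
\[
\frac1q\cdot\frac{(n-l)\,t_{n-l,q}}{n\,t_{n,1}}\le C\,t^{-3/2}q^{-1/2}\,12^{q-1}(12\sqrt3)^{-l}.
\]
Now sum over generations $h,\dots,r-1$ using the branching property.
\end{proof}

Together with (\ref{eq:pi}) the lemma gives
\begin{equation}\label{eq:width}
\PP(|\partial_r|=q,\ \G_r)\le Cq^{1/2}r^{-3}e^{-q/(4r^2)}.
\end{equation}
So on $\G_r$ the ratio $|\partial_r|/r^2$ is tight in $(0,\infty)$. For $h\le r/2$, $K\ge1$ and any set $\mathcal A$ of strips, it also gives
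\begin{equation}\label{eq:transfer}
\PP\big(S_{r,h}\in\mathcal A,\ |\partial_r|\le Kr^2,\ \G_r\big)\le C\sqrt K\max_{q\le Kr^2}\PP_q(\mathcal A).
\end{equation}

\subsection{Local metrics and the surface tension}\label{sec:metrics}

\begin{definition}
Fix an integer $\Lambda\ge2$. A \emph{patch} is a connected union of at most $\Lambda$ closed triangles. We regard it as an abstract cell complex, equipped with the weights of its \emph{interior} edges, those with both sides in the patch. A \emph{local rule} assigns a number $\psi(P,x,y)=\psi(P,y,x)\in[\Lambda^{-1},\infty]$ to each isomorphism class of patches $P$ with two distinct vertices, measurably in the weights. We require $\psi(P,x,y)\le\Lambda$ whenever $x$ and $y$ are joined by an interior edge. The associated \emph{local metric} is
\[
D(x,y):=\min\sum_{j=1}^m\psi(P_j,y_{j-1},y_j),
\]
where the minimum is over all chains of patches and vertices with $y_0=x$ and $y_m=y$.
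\end{definition}

A patch has diameter at most $\Lambda$, so $\Lambda^{-2}d\le D\le\Lambda d$ on $T_n$.

\begin{theorem}[Local metrics]\label{thm:local}
For every local rule there is a constant $\sigma\in(0,\infty)$ such that
\[
n^{-1/4}\max_{x,y\in V_n}|D(x,y)-\sigma d(x,y)|\to0\qquad\text{in probability}.
\]
\end{theorem}

\begin{proof}
{\bf Step 1: the half plane.} Build a strip of depth $h$ from a two-sided infinite sequence of independent trees. Let $a_h$ be the least cost of a chain in this strip from a fixed top vertex to the bottom. Then $\Lambda^{-2}h\le a_h\le\Lambda h$, the upper bound coming from the downward path.

Condition on the first $h$ generations and on the weights of their interior edges. Seen from the endpoint of an optimal chain, the trees below are again an independent two-sided sequence. Hence $a_{h+h'}\le a_h+a'_{h'}$, where $a'_{h'}$ is an independent copy of $a_{h'}$. So $\EE a_h/h$ converges to its infimum $\sigma$. Iterating the inequality and using the law of large numbers, we find that $(a_h/h-\sigma)^+\to0$ in probability, and hence in $L^1$. Since the means converge to $\sigma$,
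\begin{equation}\label{eq:halfplane}
a_h/h\to\sigma\qquad\text{in probability}.
\end{equation}

{\bf Step 2: one layer.} Fix a small $\delta$ and put $h:=\lfloor tN/(6\Lambda^3)\rfloor$. Consider the multiples $r$ of $h$ in $[2\delta N,N/\delta]$. Their number is bounded. For $x\in\partial_r$ let $a(x)$ be the least cost of a chain from $x$ to $\partial_{r-h}$ within the layer. We claim that, outside an event of vanishing probability, on $\G_r$ we have
\begin{equation}\label{eq:layer}
|a(x)-\sigma h|\le4\Lambda\delta h\qquad\text{for all }x\in\partial_r .
\end{equation}
By (\ref{eq:width}) we may restrict to widths $q\le Kr^2$, with $K$ fixed. By (\ref{eq:transfer}) we may then estimate the exceptional events under $\PP_q$.

Let $\beta\in(0,1)$ and $w:=\lceil\beta h^2\rceil$. Call every $w$-th top vertex, starting from the marked one, a grid vertex. The probability that some gap between consecutive grid vertices contains two trees with $Y_{\lceil\delta h\rceil}>0$ is at most
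\[
(q/w+1)\,w^2(\delta h)^{-4}\le C\beta
\]
for large $n$, with $C$ independent of $\beta$. Outside this event every top vertex is joined to a grid vertex by at most $2\lceil\delta h\rceil$ lateral edges.

For grid vertices $x$ and $y$, let $\mathcal A_{xy}$ be the event that $|a(x)-\sigma h|>\delta h$ and that, in the cylinder, the downward path from $y$ stays at distance greater than $\Lambda^3h$ from $x$. Cut the cylinder along this path and add independent trees on both sides. This produces the infinite strip of Step 1. A chain from $x$ of cost at most $\Lambda h$ stays within distance $\Lambda^3h$ of $x$. So on $\mathcal A_{xy}$ the optimal costs in the cylinder and in the infinite strip coincide. By (\ref{eq:halfplane}), $\PP_q(\mathcal A_{xy})\to0$ uniformly. For fixed $\beta$ there are boundedly many pairs $x,y$, so we may assume that none of these events occurs.

Let $x$ be a grid vertex. If the downward paths of all grid vertices came within $\Lambda^3h$ of $x$, we would have $\diam\partial_r\le2(\Lambda^3+2)h\le tN$, contrary to (\ref{eq:wide}). Hence $|a(x)-\sigma h|\le\delta h$. Each lateral edge costs at most $\Lambda$, so (\ref{eq:layer}) follows. Since $\beta$ was arbitrary, the claim is proved.

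\smallskip
{\bf Step 3: two typical points.} Suppose that $\G$ holds, and that (\ref{eq:layer}) holds for the $m$ layers with $2\delta N\le r\le H-\delta N$. Then $|mh-H|\le4\delta N$. Go from $o$ to the highest of these layers along a geodesic, cross the layers one after another, and follow a geodesic to $x_0$. This gives
\[
D(x_0,o)\le m(\sigma+4\Lambda\delta)h+4\Lambda\delta N .
\]
Conversely, take any chain from $o$ to $x_0$ and one of the layers. Let $P_k$ be the first patch which meets $\partial_{r-h}$, and let $P_j$ be the last patch before it which meets $\partial_r$. The patches $P_{j+1},\dots,P_{k-1}$ lie strictly between the two cycles. Adding at most $\Lambda$ interior edges of the layer at each end turns them into a chain across the layer. Different layers use different patches, so
\[
D(x_0,o)\ge m\big((\sigma-4\Lambda\delta)h-2\Lambda^2\big).
\]
Thus $|D(x_0,o)-\sigma H|\le C\delta(H+N)$ for large $n$, where now $C$ depends only on $\Lambda$. Since $H/N$ is tight, (\ref{eq:good}) shows that $|D(x_0,o)-\sigma d(x_0,o)|/N\to0$ in probability.

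\smallskip
{\bf Step 4: all points.} The law of $T_n$ is invariant under moving the root to a uniform oriented edge. So, given the unrooted weighted map, $x_0$ is a uniform corner of a uniform face. By Lemma~\ref{lem:euler} and the full support of $\mu$, for each $s>0$ the quantity
\[
\min_{x,y}\PP\big(d(x_0,x)\le sN,\ d(o,y)\le sN\ \big|\ \text{the unrooted weighted map}\big)
\]
is bounded away from zero in probability. The function $D-\sigma d$ is $2\Lambda$-Lipschitz in each variable. So a pair with error greater than $5\Lambda sN$ forces, with conditional probability bounded below, an error greater than $\Lambda sN$ for $(x_0,o)$. Step 3 now gives the theorem.
\end{proof}

The metric $D_\e$ is not local, since the optimal $v$ has unbounded range and different parts of a path can share it. The next lemma removes this difficulty.

\begin{lemma}\label{lem:approx}
For all $\e\ge0$ and $\delta\in(0,1)$ there is a local metric $D$ such that $D_\e\le D\le(1+C\delta)D_\e$ on every weighted triangulation of the sphere. The constant $C$ does not depend on $\delta$.
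\end{lemma}

\begin{proof}
Let $\psi(P,x,y)$ be the minimum of $\En(\gamma,v)$ over paths $\gamma$ from $x$ to $y$ along interior edges of $P$, and over functions $v$ supported on triangles all of whose sides are interior. For large $\Lambda$ this is a local rule, and $D\ge D_\e$.

Given $x\ne y$, choose a path $\gamma$ between them which minimizes $c_\e(\gamma)+\delta|\gamma|$. Then $c_\e(\gamma)\le(1+\delta/\kappa)D_\e(x,y)$. Let $z,z'$ be vertices of $\gamma$. By Lemma~\ref{lem:cost}, replacing the part $\gamma[z,z']$ by a geodesic raises $c_\e$ by at most $\omega_+d(z,z')$. Minimality therefore gives
\[
\delta\,|\gamma[z,z']|\le(\omega_++\delta)\,d(z,z').
\]
Take $R$ from Lemma~\ref{lem:localize} and put $m:=\lceil(2R+3)(1+\omega_+/\delta)\rceil$. Subpaths separated by $m$ edges of $\gamma$ are at distance at least $2R+3$, so their neighborhoods $U_R$ are disjoint.

Divide $\gamma$ alternately into pieces of $\lceil m/\delta\rceil$ edges and gaps of $m$ edges, starting with a piece. The last part may be shorter. For a piece $\alpha$, the set $U_R(\alpha)$ is a patch once $\Lambda$ is large in terms of $R$, $m$ and $\delta$. Apply Lemma~\ref{lem:localize} to each piece, with $v$ optimal for $\gamma$, and cross the gaps edge by edge. We obtain
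\[
D(x,y)\le(1+\delta)c_\e(\gamma)+\omega_+\delta|\gamma|\le(1+C\delta)D_\e(x,y).\qedhere
\]
\end{proof}

The constants which Theorem~\ref{thm:local} assigns to these local metrics converge as $\delta\to0$, because the ratios of the metrics tend to one uniformly. Call the limit $\sigma(\e)$. Then
\begin{equation}\label{eq:sigma}
n^{-1/4}\max_{x,y\in V_n}|D_\e(x,y)-\sigma(\e)d(x,y)|\to0\qquad\text{in probability}.
\end{equation}
By Lemma~\ref{lem:cost} and its proof, $\sigma$ is positive, continuous and nonincreasing. For unit weights $D_0=d$, so $\sigma(0)=1$.

\begin{remark}
Theorem~\ref{thm:local} also covers the flat metric obtained by making every triangle equilateral with unit sides, an example suggested by Miermont and mentioned as a possible extension in \cite{CLG}. Let $\psi$ be the flat distance within a patch. A shortest path between vertices consists of straight segments between vertices, and each unfolds into the triangular lattice. Cut the long segments into parts of length between $m$ and $2m$, and join each cut point to a vertex of its triangle. Each part meets $O(m)$ triangles. So for large $\Lambda$ the local metric is within a factor $1+2/m$ of the flat one, which is therefore asymptotically proportional to $d$.
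\end{remark}

\subsection{Short cycles enclose little mass}

We now prove the estimate behind $(H_3)$.

\begin{lemma}\label{lem:H3}
$\lim_{s\to0}\limsup_n\EE\,\Phi_n(s)=0$.
\end{lemma}

A short cycle around a typical face is either close to that face, and then encloses little, or far from it, which is unlikely. Similar estimates for the infinite quadrangulation appear in \cite{LGL}. We need one lemma for each case.

\begin{lemma}\label{lem:volume}
The number $v_r$ of triangles in the hull of radius $r$ satisfies $\EE[v_r;\G_r]\le Cr^4$.
\end{lemma}

\begin{proof}
Let $1\le j\le r$ and $z:=e^{-1/(2j^2)}$. By (\ref{eq:pi}), $\pi_{j-1}(p)\le Cj^{-1}z^p$. By Lemma~\ref{lem:dom} with $h=1$, the expected number of triangles between $\partial_j$ and $\partial_{j-1}$ on the event $\G_j\supset\G_r$ is at most
\[
Cj^{-1}\,\EE[\xi z^k]\sum_{q\ge1}q^{1/2}g(z)^{q-1}.
\]
Here $\EE[\xi z^k]\le Cj$ by (\ref{eq:xi}). The sum is at most $Cj^3$, because $1-g(z)\ge j^{-2}/C$. Now add over $j$.
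\end{proof}

Call a strip of depth $h$ \emph{crossed} if a path in it of length at most $h$ joins its lateral sides. This includes the case in which the sides meet. The following weak form of the boundary estimates in \cite[Section 4]{CLG} is enough for us.

\begin{lemma}\label{lem:cross}
There are absolute constants $K_0\in\mathbb N$ and $c_0\in(0,\frac12]$ such that $\PP_{K_0h^2}(\text{crossed})\le1-c_0$ for all $h\ge1$.
\end{lemma}

\begin{proof}
Fix $\delta$ with $\liminf\PP(\G)>\frac34$. For large $h$ choose $n$ with $4h\le tN\le5h$, and put $r:=\lceil2\delta N\rceil$. A crossing of $S_{r,h}$ meets every downward path, so it forces $\diam\partial_r\le3h$. By (\ref{eq:wide}) there is none on $\G$. By (\ref{eq:width}), for a large $K_0\ge2$ the strip $S_{r,h}$ is, with probability at least $\frac12$, uncrossed and of width at most $K_0h^2$, with $\G_r$ holding. Since $\PP_q(\text{not crossed})$ increases with $q$, (\ref{eq:transfer}) proves the claim for large $h$. For each of the remaining $h$, with positive probability all $K_0h^2$ trees reach the bottom, and then the strip is not crossed.
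\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:H3}]
Call a face bad if it lies inside a simple cycle $\gamma$ with
\[
|\gamma|\le sN\qquad\text{and}\qquad\mu_n(\ins\gamma)>(|\gamma|/N)^{3/2}.
\]
Then $\Phi_n(s)$ is at most $s^{1/2}$ plus the fraction of bad faces. The expectation of this fraction is the probability that the face to the left of the root edge is bad. By (\ref{eq:good}) it suffices to bound the probability that this happens on $\G$ by $Cs^{1/2}$, when $s$ is small in terms of $\delta$.

Let $\gamma$ be a cycle which makes the root face bad. Let $\ell$ be the power of two with $\ell/2<|\gamma|\le\ell$, and put $R:=\lceil\sqrt{\ell N}\rceil$. For small $s$ we have $4\ell\le R\le\delta N/2$. By (c) the inside of $\gamma$ has heights at most $\delta N/2$, so $o$ lies outside $\gamma$.

Suppose first that $\gamma$ has a vertex of height at most $R$. Then $\gamma$ avoids the outer part of the hull of radius $2R$, so $\ins\gamma$ lies in that hull. By Lemma~\ref{lem:volume} and Markov's inequality, this case has probability at most
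\[
\frac{CR^4}{(\ell/N)^{3/2}\,n}\le C(\ell/N)^{1/2}.
\]

Otherwise put $h:=2\ell$. For some multiple $r$ of $\ell$ with $R<r\le\delta N$, all heights on $\gamma$ lie in $(r-h,r)$. The cycle $\gamma$ meets a geodesic from $o$ to $x_0$, and it avoids $\partial_r$ and $\partial_{r-h}$. So it lies in the layer and separates these two cycles. Consequently each of $\lfloor q/(K_0h^2)\rfloor$ disjoint groups of $K_0h^2$ consecutive trees in $S_{r,h}$ forms a crossed strip, where $q=|\partial_r|$. Call this event $\mathcal A$.

Under $\PP_q$ the groups are independent, and each tree contributes to $Y_h$ with mean one. Ignoring the group of the tree in question, we get from Lemma~\ref{lem:cross}
\[
\EE_q[Y_h\one_{\mathcal A}]\le q\,(1-c_0)^{\lfloor q/(K_0h^2)\rfloor-1}.
\]
Since $\pi_{r-h}(p)\le8p\,r^{-3}$, Lemma~\ref{lem:dom} bounds the probability of $\mathcal A\cap\G_r$ by $C(\ell/r)^3$. The sum over the multiples $r>R$ of $\ell$ is at most $C(\ell/R)^2\le C\ell/N$.

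Adding both cases over the powers of two $\ell\le2sN$ gives $Cs^{1/2}$.
\end{proof}

\subsection{Constraints}\label{sec:reservoir}

For $(H_4)$ we use single trees of blocks. They have short boundaries, and they occur in all sizes.

\begin{lemma}\label{lem:H4}
There is an absolute constant $C_1$ such that the following event $\mathcal R_n(s)$ satisfies $\lim_{s\to0}\liminf_n\PP(\mathcal R_n(s))=1$. There is a set $Q_n\subset F_n$ with $sn\le|Q_n|\le C_1sn$ which has, for each size from $0$ to $|Q_n|$, a subset $Q$ of that size with $|\partial Q|\le C_1s^{1/4}N$.
\end{lemma}

\begin{proof}
{\bf Step 1: one tree.} The constants in this step are absolute. Let $\Xi$ be the number of triangles in a tree, and for $m\ge1$ let $y:=1-\EE e^{-\Xi/m}$. The branching property gives $1-y=\EE[e^{-\xi/m}(1-y)^k]$, that is,
\[
g(1-y)-(1-y)=\EE\big[(1-e^{-\xi/m})(1-y)^k\big].
\]
By (\ref{eq:g}) the left side equals $y-y(1+\sqrt y)^{-2}\asymp y^{3/2}$. By (\ref{eq:xi}) the right side is at most $\EE\min\{1,C(1+k)^2/m\}\le Cm^{-3/4}$. So $y\le Cm^{-1/2}$. Given this, the terms with $\sqrt m\le k\le2\sqrt m$ show that the right side is at least $m^{-3/4}/C$ for large $m$. Hence $y\asymp m^{-1/2}$ for all $m\ge1$.

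It follows that $\PP(\Xi\ge m)\le Cm^{-1/2}$ and $\EE[\Xi;\Xi<m]\le Cm^{1/2}$. For an integer $b\ge2$ and $m=b^{j+1/2}$ this gives
\[
y\le\EE\min\{1,\Xi/m\}\le Cb^{-1/4}m^{-1/2}+\PP(b^j\le\Xi<b^{j+1}).
\]
Fix $b$ so large that the last probability is at least $2c_1b^{-j/2}$ for all $j\ge0$, with $c_1>0$. Put $h_j:=\lceil c_1^{-1/2}b^{j/4}\rceil$. Say that a tree has \emph{type $j$} if $b^j\le\Xi<b^{j+1}$ and $Y_{h_j}=0$. This has probability at least $c_1b^{-j/2}$. In a layer of depth at least $h_j$, the triangles of such a tree form a set with at most $2h_j+1$ boundary edges.

\smallskip
{\bf Step 2: many trees.} Put $r:=\lceil2\delta N\rceil$ and $h:=\lfloor\delta N\rfloor$. Let $j_*$ be the largest integer with $b^{j_*}\le sn$. For small $s$ we have $h_{j_*}\le h$. Let $a>0$ and $q\ge aN^2$. By Chebyshev's inequality, the $\PP_q$-probability that some type $j\le j_*$ occurs fewer than $b^2$ times is at most
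\[
\sum_{j\le j_*}Cb^{j/2}/q\le Cs^{1/2}/a .
\]
By (\ref{eq:good}), (\ref{eq:width}) and (\ref{eq:transfer}), the strip $S_{r,h}$ therefore contains $b^2$ trees of each type $0,\dots,j_*$, with probability as close to one as we wish, once $\delta$ and then $s$ are small and $n$ is large.

List $b$ single faces outside these trees, and then the trees in order of type. These sets are disjoint. The size of each is at most one more than the total size of the preceding ones. So every integer from $0$ to the size of their union $Q_n$ is the size of a union of some of them. Finally $sn\le|Q_n|\le C_1sn$, and the lengths of their boundaries add up to at most $C_1(sn)^{1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:min}]
Form the random vector which consists of the measured space $(V_n,d/N)$, the errors in (\ref{eq:sigma}) for rational $\e\ge0$, and the variables $\Phi_n(1/m)$ and $\one_{\mathcal R_n(1/m)}$ for $m\in\mathbb N$. These vectors are tight. Along a further subsequence of any subsequence, Skorokhod's theorem makes them converge almost surely. We then sample the weighted triangulations from their conditional laws given the vectors.

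Section~\ref{sec:brownian} and Lemma~\ref{lem:euler} give (1) and $(H_2)$. Let $\e_n\to\e$. By (\ref{eq:sigma}) and the last claim of Lemma~\ref{lem:cost}, $(H_1)$ holds with $\rho=\sigma(\e)d_X$. The limits of $\Phi_n(1/m)$ decrease in $m$, and their means tend to zero by Lemma~\ref{lem:H3}. This gives $(H_3)$. By Lemma~\ref{lem:H4}, almost surely there are infinitely many $m$ for which $\mathcal R_n(1/m)$ holds for all large $n$. This gives $(H_4)$. Since $\Per_\rho=\sigma(\e)\Per$, Theorem~\ref{thm:main} follows from Theorems~\ref{thm:planar}, \ref{thm:compact} and \ref{thm:mass}.

In each such coupling the rescaled minima converge almost surely to $\sigma(\e)I(M)\in(0,\infty)$. The coupling can be built on a standard probability space, so $I(M)$ is measurable for the completed law of $X$. Its law does not depend on the subsequence, and part (1) of the corollary follows.

In the same coupling the minimizers $u_n$ are precompact, and each cluster point is the indicator of a set $\Omega$ attaining $I(M)$. The hypotheses $(H_1)$--$(H_4)$ also hold for unit weights and $\e_n=0$, with the same maps $\iota_n$. Theorem~\ref{thm:mass} then gives sets $A_n\to\Omega$ with $|A_n|=k_n$ and $|\partial A_n|/I_n(k_n)\to1$. Two sequences with the same limit are at $L^1(\mu_n)$ distance $o(1)$. As the subsequences were arbitrary, part (2) follows.
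\end{proof}

\section{Discussion and open questions}\label{sec:discussion}

Theorem~\ref{thm:planar} reduces the search for a continuum limit on a planar graph to a question about distances. On a lattice the metric $D_\e$ can favor some directions over others. On a uniform triangulation Theorem~\ref{thm:local} leaves it no such freedom, and this is why only the number $\sigma(\e)$ survives.

We have assumed that $\e_n$ stays bounded, so that the interface is a bounded number of triangles wide. The regime $1\ll\e_n\ll n$ is not covered. A ball of radius $\ell$ contains about $\ell^4$ triangles, which suggests interfaces of width $\e^{1/4}$ and $\sigma(\e)\asymp\e^{-1/4}$ for large $\e$, in place of the Euclidean $\e^{-1/2}$. We conjecture that $(\e_n/n)^{1/4}f_{\e_n}$ converges to a multiple of $\Per$ throughout this regime.

We do not know whether the set attaining $I(M)$ is almost surely unique, up to complement when $M=\frac12$. Uniqueness would strengthen Corollary~\ref{cor:min}(2), since exact minimizers for different weights would then agree on all but $o(n)$ nodes, up to the same symmetry.

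The symmetry of $W$ is used in (\ref{eq:fold}), and the bound on the degree is used from Lemma~\ref{lem:cost} onward. Removing the latter would allow one to place $u$ on the vertices of $T_n$. Finally, the method depends on planarity. It says nothing about the Erd\H os-R\'enyi graphs which were also proposed in \cite{vGB}.

\appendix

\section{Deferred proofs}\label{sec:deferred}

We first record the consequence of Euler's formula on which Lemma~\ref{lem:euler} rests.

\begin{lemma}\label{lem:faces}
If a set $A$ of faces of a triangulation of the sphere is incident to $m$ vertices, then $|A|\le2m+|\partial A|$.
\end{lemma}

\begin{proof}
The edges incident to $A$ form a plane graph with $m$ vertices, $(3|A|+|\partial A|)/2$ edges and at most $|A|+|\partial A|$ faces. Apply Euler's formula.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:euler}]
Let $S\subset V_n$, and let $A_k$ be the set of faces with a vertex within distance $k$ of $S$. Both ends of an edge of $\partial A_k$ are at distance exactly $k+1$ from $S$. So the sets $\partial A_k$ are disjoint, and $|\partial A_k|\le3n^{7/8}$ for some integer $k\in[0,n^{1/8}]$. Let $S'$ be the set of vertices within distance $n^{1/8}+1=o(N)$ of $S$. By Lemma~\ref{lem:faces}, the mass given to $S$ is at most
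\[
\frac{|A_k|}{2n-2}\le\frac{|S'|}{n+1}+o(1).
\]
This holds uniformly in $S$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:piece}]
We may assume that the $m$ centers are distinct. Take a breadth-first spanning forest of $T$ rooted at them. It has depth at most $R$. By Euler's formula $|F|+m-2$ edges lie outside the forest. Since the forest has no cycle, their duals form a connected spanning subgraph $G'$ of $G$. Choose a rooted spanning tree of $G'$. It omits $m-1$ edges of $G'$.

From this tree repeatedly remove a minimal subtree of descendants which contains at least $k$ faces of $B$. Each removed piece contains at most $1+\Delta(k-1)\le\Delta k$ faces of $B$, and fewer than $k$ are left at the end. So the number $l$ of pieces is at least $m$. At most $l+m-1<2l$ edges of $G'$ leave a piece, and each leaves at most two pieces. Hence some piece $B'$ has at most three boundary edges outside the forest.

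Extend each of these edges at both ends, along the forest, to a center. This gives at most three walks of length at most $2R+1$. Their sum with $\partial B'$ is a subset of the forest whose odd vertices are all centers. Each tree of the forest contains only one center, so this subset is empty. Therefore $|\partial B'|\le3(2R+1)$.
\end{proof}

\end{document}
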